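\documentclass[reqno,11pt]{amsart}
\usepackage[text={6in,8.5in},centering,letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{slashed}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{note}{Note}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\CSD}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
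\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Coul}{\mathit{Coul}}
\newcommand{\SWF}{\mathit{SWF}}
\newcommand{\BF}{\mathit{BF}}
\newcommand{\SW}{\mathit{SW}}
\newcommand{\Th}{\mathit{Th}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Relative Bauer-Furuta invariants for arbitrary boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define the relative Bauer-Furuta invariant of a compact spin$^c$ 4-manifold over its full Picard torus, with no hypothesis on the boundary. The invariant extends to cobordisms and satisfies a gluing formula along any closed 3-manifold. In particular, the invariants of two pieces determine the Bauer-Furuta invariants of their union. Our Floer spectra are built from the stable set of the Seiberg-Witten flow. When the boundary has $b_1=0$, we recover the invariant of Manolescu and Khandhawit.
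\end{abstract}

\maketitle
\pagestyle{plain}

\section{Introduction}

Bauer and Furuta \cite{BF} refined the Seiberg-Witten invariant of a closed spin$^c$ 4-manifold $X$ to an $S^1$-equivariant stable cohomotopy class of a Thom spectrum over the Picard torus $\Pic(X)=H^1(X;\R)/H^1(X;\Z)$. If $X$ has boundary $Y$ with $b_1(Y)=0$, there is a relative invariant
\begin{equation}\label{eq old}
\Sigma^{-b^+(X)}\Th_{Dir}(X)\rightarrow \SWF(Y)
\end{equation}
with values in Manolescu's Floer spectrum. It was introduced in \cite{Man1}, and Khandhawit \cite[Theorem~1]{Kha} completed its construction by means of the double Coulomb slice. The corresponding gluing theorem is in \cite{Man2}.

Two things go wrong when $b_1(Y)>0$. Trajectories are bounded only modulo the infinite group $H^1(Y;\Z)$, and the family of Dirac operators over $\Pic(Y)$ may have nonzero index in $K^1$. Kronheimer and Manolescu \cite{KMan} studied the case $b_1(Y)=1$. Khandhawit, Lin and Sasahira \cite{KLS1,KLS2} defined unfolded spectra for every $Y$. Their relative invariant lives on the subtorus of $\Pic(X)$ given by the kernel of $H^1(X)\to H^1(Y)$. Their gluing theorem recovers the restriction of the Bauer-Furuta invariant to such a subtorus, under homological hypotheses on the pieces. When the spin$^c$ structure on $Y$ is torsion and the triple cup product vanishes, Sasahira \cite{Sas} proved a gluing formula for the restriction to a point of $\Pic(X)$. Under the same two hypotheses, Sasahira and Stoffregen \cite{SS} constructed a Floer homotopy type over $\Pic(Y)$ and a relative invariant, without a gluing theorem.

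In this paper we remove these restrictions. Let $Z_\infty$ be the set of initial values of finite energy half-trajectories on $Y$. We define the Floer spectrum as the compactly supported, semi-infinite stable cohomotopy of $Z_\infty$. This requires no approximation of the flow and no spectral section. It does require a choice of coefficients, which we call a \emph{twist}. A twist is a family of linear Fredholm boundary value problems for $Y$, parametrized by a space which maps to $\Pic(Y)$ (Definition~\ref{def twist}). The linearized equations on $X$ form a twist, which takes over the role of $\Sigma^{-b^+(X)}\Th_{Dir}(X)$.

\begin{theorem}\label{thm main}
Let $Y$ be any closed oriented spin$^c$ 3-manifold. Each twist $\xi$ on $Y$ determines an $S^1$-spectrum $\SWF(Y;\xi)$. A compact connected spin$^c$ 4-manifold $X$ with a base point and with $\partial X=Y$ determines a twist $\xi_X$, parametrized by all of $\Pic(X)$, and a class
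\[ \BF(X)\in \pi_0^{S^1}\SWF(Y;\xi_X). \]
Up to canonical isomorphism, the group and the class are independent of metrics, connections and perturbations.

If $b_1(Y)=0$, then $\SWF(Y;\xi_X)$ is equivalent to the spectrum of maps from $\Sigma^{-b^+(X)}\Th_{Dir}(X)$ to $\SWF(Y)$, and $\BF(X)$ corresponds to \eqref{eq old}. If $Y$ is empty, $\BF(X)$ is the Bauer-Furuta invariant.
\end{theorem}

The class $\BF(X)$ is a special case of a cobordism map. By a morphism of spectra we mean a natural transformation of the cohomology theories that they represent on finite $S^1$-complexes. Cobordisms carry finitely many base points, with at least one in each component that misses the incoming boundary.

\begin{theorem}\label{thm glue}
A spin$^c$ cobordism $W$ from $Y_0$ to $Y_1$ takes a twist $\xi$ on $Y_0$ to a twist $W\xi$ on $Y_1$ and induces a morphism $W_*:\SWF(Y_0;\xi)\to\SWF(Y_1;W\xi)$. A product cobordism induces the identity. If $W=W_1\cup_{Y_1}W_2$ is a composite cobordism from $Y_0$ to $Y_2$, there is an isomorphism
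\[ \SWF(Y_2;W_2W_1\xi)\simeq\bigvee_{\ft}\SWF(Y_2;(W,\ft)\xi), \]
given by restriction and change of gauge, under which
\[ W_{2*}\circ W_{1*}=\sum_\ft (W,\ft)_* . \]
Here $\ft$ runs over the spin$^c$ structures on $W$ which restrict to the given ones on $W_1$ and $W_2$, and the sum is finite on each class.
\end{theorem}

The 3-manifolds may be disconnected, and their spin$^c$ structures need not be torsion. For closed manifolds we obtain each spin$^c$ structure separately, over the whole Picard torus.

\begin{corollary}\label{cor pair}
Let $X=X_0\cup_Y X_1$ be a closed 4-manifold, where $X_0$ and $X_1$ are connected spin$^c$ 4-manifolds with nonempty boundaries $Y$ and $-Y$. For each spin$^c$ structure $\ft$ on $X$ which restricts to the given ones, there is a bilinear pairing, defined by the equations on a cylinder over $Y$ and by linear data on $X$, such that
\[ \BF(X,\ft)=\langle \BF(X_0),\BF(X_1)\rangle_\ft . \]
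\end{corollary}

For example, the complement of a regular elliptic fiber in a $K3$ surface has nonzero relative invariant. Its boundary $T^3$ is excluded in \cite{Sas,SS}.

Several ideas come from earlier work. Lipyanskiy \cite{Lip}, following Atiyah and Mrowka-Ozsv\'ath, developed Floer theory with semi-infinite cycles. There, as here, cobordisms act by fiber products and the product cobordism is handled by shrinking its length. Section~\ref{sec prelim} is a variant of the infinite dimensional cohomology of G\c{e}ba and Granas \cite{GG}; see also \cite{Abb}. Robbin and Salamon \cite{RS} described the Conley index through the unstable set, and Maegawa \cite{Mae} gave a construction for closed 4-manifolds based on local properness. The need for twisting was pointed out by Furuta and formalized by Douglas \cite{Dou}. Work of Behrens, Hedenlund and Kragh on Seiberg-Witten theory as twisted spectra is cited in \cite{HM}; we have not seen it.

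We treat only $S^1$-equivariance. For $b_1(Y)>0$, we do not identify our spectra with those of \cite{KLS1,SS}, nor their homology with monopole Floer homology.

Section~\ref{sec prelim} sets up the cohomotopy theory and Section~\ref{sec sw} contains the estimates. We define the Floer spectra in Section~\ref{sec floer} and the cobordism maps in Section~\ref{sec cob}. In Section~\ref{sec main}, we compare with finite dimensional approximation and prove the theorems. Appendix~\ref{app} relates Conley indices to stable sets.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries: Compact perturbations of a locally proper map}\label{sec prelim}

Let $G=S^1$. Spaces are separable and metrizable, maps are equivariant and subsets are invariant. Let $\HH$ be the Hilbert completion of the universe $\R^\infty\oplus\C^\infty$, and let $\{\cdot,\cdot\}$ denote stable $G$-maps in this universe. A \emph{parameter space} is a locally compact space $P$ with trivial action. A Hilbert bundle over $P$ is the sum of a real bundle and a complex bundle, with $G$ acting by scalars on the second. By a partition of unity, it is a summand of $P\times\HH$. We call a continuous map \emph{compact} if every point has a neighborhood with precompact image.

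\begin{definition}\label{def field}
A \emph{field} consists of a space $\cX$ over $P$, a locally closed subset $Z\subset\cX$, and a map $\sigma:\cX\to\cF$ over $P$ to a Hilbert bundle, such that each point of $Z$ has a closed neighborhood in $Z$ on which $\sigma$ is proper.

A \emph{cycle} is a compact map $\kappa:U\to\cF\oplus\HH^m$ over $P$, defined on an open set $U\subset Z\times\HH^m$, such that the equation
\[ (\sigma(z),e)=\kappa(z,e) \]
has a compact set of solutions. It is \emph{extended} if $\kappa$ is given as a compact map on an open subset of $\cX\times\HH^m$. A homotopy is a cycle for $Z\times[0,1]$. We write $\h(Z,\sigma)$ for the set of cycles modulo homotopy and the stabilization $\kappa\mapsto\kappa\oplus0$ on $U\times\HH$.
\end{definition}

We usually specify a cycle by its equations. Shrinking $U$ around the solution set is a homotopy. Cycles restrict to closed subsets of $Z$, and a cycle for an open subset of $Z$ is a cycle for $Z$. Cycles for two fields have a product. Adding a compact map to $\sigma$ does not change $\h(Z,\sigma)$. Neither does a homeomorphism of $Z$ covered by a bundle isomorphism which preserves compact maps in both directions; the parameter space plays no other role. In particular, we may apply strongly continuous automorphisms of $\cF$, which we call row operations.

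The first lemma allows us to eliminate a linear equation together with the variable that it determines.

\begin{lemma}\label{lem elim}
Let $(Z,\sigma)$ be a field, $\cK$ a Hilbert bundle and $L:\cK\to\cF$ a bundle map. Put $\sigma'(z,e)=(\sigma(z)+Le,e)$ on $Z\times_P\cK$. There is a natural bijection $\h(Z,\sigma)\cong\h(Z\times_P\cK,\sigma')$. A cycle whose $\cK$-component is the equation $e=0$ corresponds to its restriction to $e=0$.
\end{lemma}

\begin{proof}
A row operation reduces us to $L=0$. The map is then $s_\cK:\kappa\mapsto\kappa\oplus0$. For $\cK=P\times\HH$ it is bijective by the definition of $\h$, because a permutation of the factors of $\HH^m$ is isotopic to the identity through equivariant isometries. In general, choose $\cK'$ with $\cK\oplus\cK'=P\times\HH$. In the sequence of three maps $s_\cK,s_{\cK'},s_\cK$, both consecutive composites are bijective, so each map is bijective. The last statement follows from the homotopy $\kappa(z,te)$, which does not move the solutions.
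\end{proof}

Thus auxiliary variables may range over any Hilbert bundle. By adding a complement to $\cF$, we may also regard $\sigma$ as a map to $\HH$. For a finite dimensional $V\subset\HH$, the space $Z_V=Z\cap\sigma^{-1}(V)$ is then locally compact. Write $Z_V^+$ for its one-point compactification.

\begin{proposition}\label{prop finite}
There is a natural bijection $\h(Z,\sigma)\cong\colim_V\{Z_V^+,S^V\}$. Every class contains an extended cycle, which is unique up to stabilization and extended homotopy. If $Z=Z_1\supset Z_2\supset\cdots$ are closed subsets, then $\h(\bigcap Z_j,\sigma)=\colim_j\h(Z_j,\sigma)$.
\end{proposition}

\begin{proof}
First take $m=0$. Given a cycle, choose a closed neighborhood $N$ of its solution set such that $\sigma|_N$ is proper and $\kappa(N)$ is precompact. Then $\sigma-\kappa$ is proper on $N$, so it is bounded away from zero on $\partial N$. For large $V$, the linear homotopy from $\kappa$ to its projection to $V$ is therefore a homotopy of cycles on the interior of $N$. The same applies to homotopies.

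If $\kappa$ takes values in $V$, all solutions lie in $Z_V$, and $\sigma-\kappa$ is a map from an open subset of $Z_V$ to $V$ with compact zero set. Homotopy classes of such maps are the homotopy classes of pointed maps $Z_V^+\to S^V$. Conversely, given such a map $f$, the equivariant Tietze theorem extends $\sigma-f$ to a $V$-valued map on an open subset of $\cX$. This is an extended cycle. Two extensions are linearly homotopic, and homotopies extend in the same way.

Allowing $m>0$ replaces $Z_V$ and $V$ by $Z_V\times V'$ and $V\oplus V'$, which gives stable maps. The last statement holds for each $V$, again by the Tietze theorem.
\end{proof}

In particular $\h(Z,\sigma)$ is an abelian group, and disjoint unions give direct sums. For a finite pointed $G$-complex $K$ and a representation $V'$, the field $(Z\times(K\setminus *),\sigma\oplus 0_{V'})$ gives the group
\[ \colim_V\{Z_V^+\wedge K,S^{V\oplus V'}\}. \]
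This is a filtered colimit of cohomology theories in $K$, hence a cohomology theory. The category of finite $G$-spectra is essentially countable. By the Brown-Adams theorem \cite{Nee}, the theory is represented by a $G$-spectrum, unique up to equivalence, and natural transformations are induced by maps of spectra. All constructions below carry $K$ and $V'$ along without change, and we omit them from the notation.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Seiberg-Witten map and the stable set}\label{sec sw}

We use the conventions of \cite{KM} and fix an integer $k\ge4$. Let $Y$ be a closed oriented Riemannian spin$^c$ 3-manifold with a reference connection $B_0$. Let $\Coul(Y)$ be the $L^2_{k+1/2}$ space of pairs $(b,\psi)$ with $d^*b=0$. The group $G$ acts by scalars on spinors. Let $\cH_Y$ be the space of imaginary harmonic 1-forms and $\Gamma_Y$ the group of harmonic maps $Y\to S^1$. Put $q(\psi)=\rho^{-1}(\psi\psi^*)_0$. As in \cite{KLS1}, we use the balanced Chern-Simons-Dirac functional
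\[ \CSD(b,\psi)=-\frac12\int_Y b\wedge db+\frac12\int_Y\langle \slashed D_{B_0+b}\psi,\psi\rangle , \]
which is invariant under all gauge transformations. Its gradient, projected to the slice, is
\[ F(b,\psi)=(*db+q(\psi)-d\zeta(\psi),\ \slashed D_{B_0+b}\psi+\zeta(\psi)\psi), \]
where $\Delta\zeta=d^*q(\psi)$ and $\zeta$ has mean zero on each component. Write $F=D+Q$ with $D=(*d,\slashed D_{B_0})$. Let $\Pi^-$ and $\Pi^+$ be the nonpositive and positive spectral projections of $D$. A \emph{trajectory} is a continuous path in $\Coul(Y)$ with $\dot y=-F(y)$. The functional $\CSD$ decreases along nonconstant trajectories.

Let $W$ be a compact spin$^c$ cobordism from $Y_0$ to $Y_1$. Choose a metric and a reference connection $A_0$ which are products on disjoint collars of length greater than $1$, and an imaginary self-dual form $\omega$ which vanishes on the collars. The Seiberg-Witten map is
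\[ \SW(a,\phi)=(d^+a-q(\phi)+\omega,\ \slashed D^+_{A_0+a}\phi), \]
and $\hat D=(d^+,\slashed D^+_{A_0})$ is its linear part. If $B_0^t$ is flat, the choice $\omega=\frac12F^+_{A_0^t}$ gives the unperturbed equations.

The \emph{double Coulomb slice} $\Coul(W)$ consists of the $L^2_{k+1}$ pairs $(a,\phi)$ such that $a$ is coclosed, its restriction to $\partial W$ is coclosed, and $\star a$ has integral zero over each boundary component. The map $\SW$ takes values in an $L^2_k$ space $\cF_W$, and $\SW-\hat D$ is compact on bounded sets. We use the following facts from \cite[Propositions~1 and~2]{Kha}.
\begin{itemize}
\item The 1-forms in the slice are a complement to the exact forms. The projection is given by a Dirichlet problem, so it is bounded in $L^2_j$ for $j\geq1$.
\item Restriction gives linear maps $r_i:\Coul(W)\to\Coul(Y_i)$, and $(\hat D,\Pi^+r_0,\Pi^-r_1)$ is Fredholm, with the corresponding elliptic estimates.
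\end{itemize}
On a collar, the $\Coul(Y_i)$-component of an element of $\ker\hat D$ satisfies $\dot y+Dy=0$. Hence $\Pi^-r_0$ and $\Pi^+r_1$ are compact on $\ker\hat D$.

Let $\cH_W\cong H^1(W;i\R)$ be the space of closed forms in the slice, and let $\Gamma_W$ be the group of $u:W\to S^1$ with $u^{-1}du\in\cH_W$. On a collar, putting each time slice of a solution in Coulomb gauge gives a trajectory with the same boundary value. Conversely, a trajectory $(b,\psi)$ on $[0,T]$ gives the solution $(b+\zeta(\psi)dt,\psi)$ on the cylinder. A gauge transformation equal to $1$ at both ends moves it into the slice.

\begin{lemma}\label{lem bound}
\begin{enumerate}[(i)]
\item There are constants $c>0$ and $C_W$ such that every solution $y=(a,\phi)$ satisfies $c\|da\|_{L^2}^2\le\CSD(r_0y)-\CSD(r_1y)+C_W$.
\item A set of solutions on which $\CSD(r_0y)-\CSD(r_1y)$ is bounded above is, modulo $\Gamma_W$, bounded in $C^\infty$ on compact subsets of the interior.
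\item A set of solutions whose boundary values are bounded modulo $\Gamma_{Y_0}\times\Gamma_{Y_1}$ is bounded in $\Coul(W)$ modulo $\Gamma_W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the energy identity of \cite[\S4.5]{KM}. The topological energy equals $2(\CSD(r_0y)-\CSD(r_1y))+\int F_{A_0^t}\wedge da$ up to a constant, and the integral is absorbed by the term $\|da\|^2$ of the analytic energy.

In (ii) and (iii), $\|da\|_{L^2}$ is bounded by (i). Use $\Gamma_W$ to bound the $\cH_W$-component of $a$. Then $a$ is bounded in $L^2_1$. In case (iii), the harmonic parts of the boundary values are now bounded, so the boundary values themselves are bounded.

The Weitzenb\"ock formula gives $\Delta|\phi|^2\le C|\phi|^2-c|\phi|^4$. In case (iii), the maximum principle bounds $\phi$ in $L^\infty$. The equations and the elliptic estimates now bound, in turn, $\phi$ in $L^2_1$, $a$ in $L^2_2$, $\phi$ in $L^2_{7/4}$, and $y$ in $L^2_{9/4}$. This last space is an algebra, and bootstrapping continues up to $L^2_{k+1}$. In case (ii), apply the maximum principle to $\chi^2|\phi|^2$ for a cut-off function $\chi$, and use the interior estimates.
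\end{proof}

Applying (ii), and then (iii) on $[0,T-\epsilon]\times Y$, we obtain the following.

\begin{lemma}\label{lem traj}
Consider a set of trajectories on $[0,T]$ along which the drop of $\CSD$ is bounded, and let $\epsilon>0$. Their values on $[\epsilon,T-\epsilon]$ are bounded modulo $\Gamma_Y$. If their initial values are bounded, then their values on $[0,T-\epsilon]$ are bounded. \qed
\end{lemma}

\begin{lemma}\label{lem conv}
Let $y_j:[0,T]\to\Coul(Y)$ be uniformly bounded solutions of $\dot y_j+Dy_j=g_j$, with $\{g_j\}$ precompact in $L^4([0,T];L^2_k)$. For $\epsilon>0$, the paths $\Pi^-y_j$ are precompact in the uniform topology on $[0,T-\epsilon]$, and so are the paths $\Pi^+y_j$ on $[\epsilon,T]$. If $\{\Pi^+y_j(0)\}$ is precompact, the latter holds on $[0,T]$. The hypothesis holds for uniformly bounded trajectories.
\end{lemma}

\begin{proof}
We have
\[ \Pi^+y_j(t)=e^{-tD}\Pi^+y_j(0)+\int_0^te^{-(t-s)D}\Pi^+g_j(s)\,ds, \]
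and a similar formula for $\Pi^-y_j(t)$ starting from $T$. The operator $e^{-t|D|}$ is compact for $t>0$, and its norm from $L^2_k$ to $L^2_{k+1/2}$ is $O(t^{-1/2})$. This proves the first statements. Bounded trajectories are precompact in $C^0([0,T];L^2_k)$ by the Arzel\`a-Ascoli theorem, and $Q$ is continuous on $L^2_k$.
\end{proof}

By Lemma~\ref{lem traj}, the critical points are bounded modulo $\Gamma_Y$. Choose $C_0$ with $|\CSD|<C_0$ on them. From now on, the letter $C$ denotes a number greater than $C_0$.

\begin{definition}
Let $Z_{C,T}\subset\Coul(Y)$ be the set of initial values of trajectories on $[0,T)$ along which $\CSD\ge-C$. The \emph{stable set} $Z_\infty$ is the set of initial values of trajectories on $[0,\infty)$ along which $\CSD$ is bounded below. A closed $\Gamma_Y$-invariant set $Z\subset\Coul(Y)$ has \emph{stable type} if $\Pi^-$ maps bounded subsets of $Z$ to precompact sets.
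\end{definition}

\begin{proposition}\label{prop stable}
The sets $Z_{C,T}$ and $Z_\infty$ have stable type, and $Z_\infty=\bigcap_TZ_{C,T}$.
\end{proposition}

\begin{proof}
Take a bounded sequence in $Z_{C,T}$. By Lemma~\ref{lem traj}, the corresponding trajectories are bounded on compact subintervals of $[0,T)$. By Lemma~\ref{lem conv}, the projections $\Pi^-$ of the initial values are precompact. If the initial values converge, a subsequence of the trajectories converges on compact subintervals. Hence $Z_{C,T}$ is closed, and the same argument gives $\bigcap_TZ_{C,T}\subset Z_\infty$.

Conversely, suppose that $\CSD$ is bounded below on a half-trajectory. Modulo $\Gamma_Y$, its translates subconverge to a trajectory on which $\CSD$ is constant, that is, to a critical point. Hence $\CSD>-C_0$ along it.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Floer spectra}\label{sec floer}

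\subsection{Twists}
Let $\tilde P\to P$ be a principal $\Gamma_Y$-bundle over a parameter space, with a $\Gamma_Y$-equivariant map $p:\tilde P\to\cH_Y$. Then $p$ induces a map $P\to\Pic(Y)$. The bundle
\[ \cV=\tilde P\times_{\Gamma_Y}\Coul(Y) \]
is a Hilbert bundle with origin $p$. The vector field $F$ acts in its fibers. We again write $F=D+Q$, where now $D=(*d,\slashed D_{B_0+p})$.

The projections $\Pi^\pm$ will be taken in local trivializations. If $\chi$ is a continuous function equal to $0$ near $-\infty$ and to $1$ near $+\infty$, then $\chi(D)-\Pi^+$ is a norm-continuous family of compact operators. Statements modulo compact operators therefore do not depend on the trivialization.

\begin{definition}\label{def twist}
A \emph{twist} $\xi$ on $Y$ consists of $(\tilde P,p)$ as above, Hilbert bundles $\cE,\cF$ over $P$, and norm-continuous families of affine maps $l:\cE\to\cF$ and $r:\cE\to\cV$. On each fiber, the linear parts must satisfy the following conditions.
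\begin{enumerate}[(T1)]
\item The map $(l,\Pi^-r)$ to $\cF\oplus\operatorname{Im}\Pi^-$ is Fredholm.
\item The map $\Pi^+r$ is compact on $\ker l$.
\end{enumerate}
\end{definition}

By (T1) and a partition of unity, $l$ has a continuous right parametrix $N$. Put $M=rN$. Since $l(1-Nl)$ is compact and $l$ has closed range, (T2) shows that
\begin{equation}\label{eq M}
\Pi^+(r-Ml)\ \text{ is compact.}
\end{equation}

A set $Z$ of stable type defines a subset of $\cV$, which we also denote by $Z$. Consider
\[ \sigma:\cE\oplus\cV\to\cF\oplus\cV,\qquad\sigma(x,z)=(lx,rx-z). \]
Over a compact subset of $P$, this map is proper on closed bounded subsets of $\cE\times_PZ$. Indeed, suppose that $\sigma(x_j,z_j)$ converges. After passing to a subsequence, $\Pi^-z_j$ converges. Then $(lx_j,\Pi^-rx_j)$ converges, so a subsequence of $x_j$ converges by (T1), and $z_j$ converges with it. We write $\h(Z;\xi)$ for the group of this field.

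\begin{definition}
Put $\h(Y;\xi)=\h(Z_\infty;\xi)$. The \emph{Floer spectrum} $\SWF(Y;\xi)$ is the $G$-spectrum which represents the corresponding cohomology theory.
\end{definition}

\begin{rem}
Over a point, $\cE=\operatorname{Im}\Pi^-$ and $\cF=0$ define a twist on any $Y$. A spectral section, when one exists, defines a twist over $\Pic(Y)$ in the same way. If $Y$ is empty and $P$ is compact, a twist is a family of Fredholm operators, and Lemma~\ref{lem elim} gives $\h(\emptyset;\xi)=\{\Th(\Ind l),S^0\}$.
\end{rem}

\begin{lemma}\label{lem family}
Let $\xi_s$ be twists which differ only in $l$ and $r$, and which depend smoothly on a point $s$ of a simplex $\Delta$. Let $\xi_\Delta$ be the resulting twist over $P\times\Delta$. Then the restriction $\h(Z;\xi_\Delta)\to\h(Z;\xi_s)$ is an isomorphism for each $s$.
\end{lemma}

\begin{proof}
Constant terms are compact, so we may assume that $\sigma_s$ is linear. Let $\Pi=1\oplus\Pi^+$ on $\cE\oplus\cV$, and write $\equiv$ for equality modulo compact operators. By (T1), $\sigma_s$ is Fredholm on the image of $\Pi$. A partition of unity gives a continuous family $N_s$ with $N_s\sigma_s\Pi\equiv\Pi$.

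Along the rays from a point $s_0$, solve $\dot A_s=-A_s\dot\sigma_sN_s$ with $A_{s_0}=1$. The operators $A_s$ are invertible, and the derivative of $A_s\sigma_s\Pi$ is compact. Since $1-\Pi$ is compact on $\cE\times_PZ$, the difference $A_s\sigma_s-\sigma_{s_0}$ is compact there. The field is thus isomorphic to one which is constant in $s$.
\end{proof}

\subsection{Transport of cycles}
The initial value problem for $F$ is not well posed, but cycles can still be moved by the flow. Let $\cY_j$ be the bundle of paths $[0,1]\to\cV$ of class $L^2_j$ on $[0,1]\times Y$. For $T\ge0$, let $y=S_T(u,g)$ be the solution of
\[ \dot y+TDy=Tg,\qquad y(0)+y(1)=u. \]
We use this antiperiodic condition because it needs no spectral splitting over $P$.

\begin{lemma}\label{lem S}
The operators $S_T$ from $\cV\oplus\cY_k$ to $C^0([0,1];\cV)$ and to $\cY_k$ are strongly continuous on $[0,\infty)\times P$. Over a compact set of parameters, they map bounded sets to precompact subsets of $\cY_k$. For $T>0$, $S_T$ is an isomorphism onto $\cY_{k+1}$.
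\end{lemma}

\begin{proof}
For $g=0$ we have $y=e^{-tTD}(1+e^{-TD})^{-1}u$, and this multiplier has norm at most $1$. For bounded $T$, the derivative $\partial_t^jy$ is therefore bounded in $C^0([0,1];L^2_{k+1/2-j})$ for all $j$. The Arzel\`a-Ascoli theorem gives precompactness in $\cY_k$. For $T>0$, integrating in $t$ gains half a derivative, so $y\in\cY_{k+1}$.

For $u=0$, antiperiodicity gives $\|\dot y\|^2+T^2\|Dy\|^2=T^2\|g\|^2$ and $\|y\|\le\|\dot y\|$ in $L^2$. Hence $\|Dy\|\le\|g\|$ and $\|y\|\le T\|g\|$. Apply this to powers of $D$, and use the equation for the time derivatives. This bounds $y$ in $\cY_{k+1}$, uniformly for bounded $T$.

Continuity in the parameters is clear for smooth data, and follows in general from the uniform bounds. For $T>0$, the inverse is $y\mapsto(y(0)+y(1),\,T^{-1}\dot y+Dy)$.
\end{proof}

Let $c=(U,\kappa)$ be an extended cycle for some set of stable type. Its \emph{transport} $c^T$ is the following system in the variables $(x,z)\in\cE\oplus\cV$ and $(v,g,e)\in\cV\oplus\cY_k\oplus\HH^m$:
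\begin{equation}\label{eq transport}
(lx,rx-v,e)=\kappa(x,v,e),\qquad g+Q(y)=0,\qquad y(0)-v=0,
\end{equation}
where $y=S_T(v+z,g)$. A solution consists of a solution $(x,v,e)$ of $c$ and a trajectory which runs from $v$ to $z$ in time $T$.

\begin{lemma}\label{lem transport}
Let $Z$ have stable type. There are row operations, continuous in $T\geq0$, which turn \eqref{eq transport} on $\{z\in Z\}$ into a compact perturbation of
\[ (lx,\ rx-v,\ e,\ g,\ z-v). \]
Consequently $c^T$ defines a class in $\h(Z;\xi)$ whenever its solution set is compact, a compact family in $T$ is a homotopy, and $c^0$ defines the same class as $c$.

For $T$ in a compact interval, the solution set is compact provided that $(x,v,e)$ stays in a compact subset of $U$ and the trajectories are uniformly bounded.
\end{lemma}

\begin{proof}
The term $Q(y)$ is compact by Lemma~\ref{lem S}. Put $\tau=\tanh(TD/2)$, with positive and negative parts $\tau^\pm\geq0$, and put $K_Tg=S_T(0,g)(0)$. Then $y(0)=\frac12(1+\tau)(v+z)+K_Tg$, so
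\[ 2(y(0)-v)=(1+|\tau|)(z-v)-2\tau^-z+2\tau^+v+2K_Tg. \]
The term $\tau^-z$ is compact, jointly in $T$, because $Z$ has stable type. Moreover,
\[ \tau^+v=\tau^+(r-Ml)x+\tau^+M(lx)-\tau^+(rx-v), \]
and the first term on the right is compact by \eqref{eq M}. The other two terms, and the term $K_Tg$, are removed by row operations. Multiplying by $(1+|\tau|)^{-1}$ leaves $z-v$ plus a compact map.

Lemma~\ref{lem elim} eliminates $g$ and $z-v$, and leaves the field of $\xi$. For $T=0$, the last two equations of \eqref{eq transport} are $g=-Q((v+z)/2)$ and $z=v$. Scaling the first of these to $g=0$ shows that $c^0$ is equivalent to $c$.

Finally, if the trajectories are uniformly bounded, then differentiating their equation bounds $g$ in $\cY_k$. So $y$, and with it $g=-Q(y)$, is precompact in $\cY_k$. The last equation, in its new form, shows that $z$ is precompact.
\end{proof}

\begin{proposition}\label{prop short}
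For $C>C_0$, the restriction $\h(Z_{C,1};\xi)\to\h(Y;\xi)$ is an isomorphism.
\end{proposition}

\begin{proof}
If a trajectory runs in time $T$ from $v$ to a point of $Z_{C,T'}$, then $v\in Z_{C,T+T'}$. Such trajectories are bounded when $v$ is bounded, by Lemma~\ref{lem traj}. By Lemma~\ref{lem transport}, $c\mapsto c^T$ defines a map
\[ \h(Z_{C,T+1};\xi)\to\h(Z_{C,1};\xi). \]
If $c$ is a cycle for one of these two sets, then the transports $c^t$, $0\le t\le T$, form a homotopy over the same set. Hence this map is inverse to restriction. Now let $T\to\infty$ and apply Propositions~\ref{prop finite} and~\ref{prop stable}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Cobordism maps and gluing}\label{sec cob}

\subsection{The cobordism map}
Let $W$ be a cobordism from $Y_0$ to $Y_1$, with a finite set $o$ of base points such that every component meets $Y_0\cup o$. Let $\xi$ be a twist on $Y_0$. The group $\Gamma_W$ acts freely and properly on
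\[ \hat P=\tilde P\times\operatorname{Map}(o,S^1)\times\cH_W, \]
where it acts on the first two factors by restriction. Put $P'=\hat P/\Gamma_W$ and $\tilde P'=\hat P\times_{\Gamma_W}\Gamma_{Y_1}$, and let $p'$ be induced by $r_1:\cH_W\to\cH_{Y_1}$.

Let $\cU_W$ be the $L^2$-complement of $\cH_W$ in $\Coul(W)$, and write $y=w+y'$ accordingly. The spaces $\cU_W$ and $\cF_W$ give bundles over $P'$. We define the twist $W\xi$ by
\begin{gather*}
\cE'=\cE\oplus\cU_W,\qquad\cF'=\cF\oplus\cV\oplus\cF_W,\\
l'(x,y)=(lx,\ rx-r_0y,\ \hat D_wy'),\qquad r'(x,y)=r_1y,
\end{gather*}
where $\hat D_w=(d^+,\slashed D^+_{A_0+w})$. Condition (T2) holds because $\Pi^+r_1$ is compact on $\ker\hat D_w$. To check (T1), use \eqref{eq M} and its analogue for $W$. Modulo row operations and compact operators, they let us replace $r$ by $\Pi^-r$ and $r_0$ by $\Pi^+r_0$. Then $(l',\Pi^-r')$ becomes the direct sum of the Fredholm operators $(l,\Pi^-r)$ and $(\hat D_w,-\Pi^+r_0,\Pi^-r_1)$.

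For an extended cycle $c=(U,\kappa)$ on $Y_0$, let $W_*c$ be the system
\begin{equation}\label{eq cob}
(lx,rx-r_0y,e)=\kappa(x,r_0y,e),\qquad \SW(y)=0,\qquad r_1y-z=0.
\end{equation}

\begin{note}
The slice is not essential in \eqref{eq cob}. Let $\mathcal C(W)$ be the space of $L^2_{k+1}$ configurations which are in Coulomb gauge on $\partial W$. Let $\cG(W)$ be the group of $L^2_{k+2}$ gauge transformations which are harmonic on $\partial W$. Then $\mathcal C(W)=\cG(W)\times_{\Gamma_W}\Coul(W)$, and \eqref{eq cob} is $\cG(W)$-equivariant. We may therefore replace the pair $(\Coul(W),\Gamma_W)$ by $(\mathcal C(W),\cG(W))$, or use any other closed linear slice.

Two slices differ by gauge transformations which are locally bounded in $L^2_{k+2}$. Multiplication by these preserves precompactness in $L^2_k$. Hence a change of slice is an isomorphism in the sense of Section~\ref{sec prelim}.
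\end{note}

\begin{proposition}\label{prop cob}
Given $C$, let $C'$ be sufficiently large. If $c$ is an extended cycle for $Z_{C',1}(Y_0)$, then $W_*c$ is an extended cycle for $Z_{C,1}(Y_1)$. This defines a homomorphism
\[ W_*:\h(Y_0;\xi)\to\h(Y_1;W\xi). \]
Up to canonical isomorphism, it is independent of the metric, $A_0$ and $\omega$ outside the collars.
\end{proposition}

\begin{proof}
Consider solutions of \eqref{eq cob} with $z\in Z_{C,1}$. Apply Lemma~\ref{lem bound}(i) to $W$ with an incoming collar of length $1$ removed. It gives a lower bound $\CSD\ge-C'$ on that collar, where $C'$ depends only on $C$ and $W$. Thus $r_0y\in Z_{C',1}$, and $(x,r_0y,e)$ lies in the compact solution set of $c$. In particular $r_0y$ is bounded modulo $\Gamma_{Y_0}$.

By Lemma~\ref{lem bound}(i) again, $\CSD$ is bounded above on an outgoing collar of length $1$. Join the trajectory on this collar to the one which starts at $z$. Lemma~\ref{lem traj} shows that $z$ is bounded modulo $\Gamma_{Y_1}$. By Lemma~\ref{lem bound}(iii), we may use $\Gamma_W$ to make $y$ bounded.

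Now $r_0y$ is bounded and $\Gamma_{Y_0}$ acts properly on $\cH_{Y_0}$. It follows that the point of $\tilde P$, together with $(x,r_0y,e)$, stays in a compact set. The sets of values of $\hat Dy$, of $r_0y$ and of $\Pi^-r_1y=\Pi^-z$ are precompact, so $y$ is precompact by the elliptic estimate. The solution set is closed, hence compact.

The same argument applies to homotopies, and the construction commutes with restriction in $C$ and $C'$. Propositions~\ref{prop finite} and~\ref{prop short} give the homomorphism.

For a smooth family of metrics, connections and perturbations, fix one slice as in the note. Identify the spinor bundles and the bundles of self-dual forms in the usual way. We obtain a smooth family of twists, and the estimates above are uniform. So \eqref{eq cob} is a cycle for the whole family, and Lemma~\ref{lem family} identifies its restrictions. The space of choices is convex. Applying the lemma to triangles shows that the identifications are canonical.
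\end{proof}

\begin{definition}
Let $X$ be connected with one base point, regarded as a cobordism from $\emptyset$ to $Y$. Let $\xi_0$ be the zero twist over a point, so that $\h(\emptyset;\xi_0)=\{S^0,S^0\}$. We define $\xi_X=X\xi_0$ and $\BF(X)=X_*(1)$.
\end{definition}

The parameter space of $\xi_X$ is $(S^1\times\cH_X)/\Gamma_X=\Pic(X)$. The class $\BF(X)$ is given by the equations
\begin{equation}\label{eq BF}
\SW(y)=0,\qquad r_1y=z\in Z_\infty .
\end{equation}

\subsection{Composition}
Let $W_1:Y_0\to Y_1$ and $W_2:Y_1\to Y_2$ be cobordisms. Let $W$ be their union, with the base points of both. Gluing the spinor bundles by $u\in\Gamma_{Y_1}$ gives a spin$^c$ structure on $W$. By the Mayer-Vietoris sequence, the structures which restrict to the given ones correspond in this way to
\[ \cT=H^1(Y_1;\Z)\big/\big(\operatorname{Im}H^1(W_1;\Z)+\operatorname{Im}H^1(W_2;\Z)\big). \]
Fix a representative $u$ for each $\ft\in\cT$. The forms $\frac12F^+_{A_0^t}-\omega$ on the two pieces agree near $Y_1$. We can therefore choose $A_0$ and $\omega$ on $(W,\ft)$ so that its equations restrict to the given ones.

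\begin{proposition}\label{prop glue}
There is an isomorphism $\h(Y_2;W_2W_1\xi)\cong\bigoplus_{\ft\in\cT}\h(Y_2;(W,\ft)\xi)$ which takes $W_{2*}W_{1*}c$ to $((W,\ft)_*c)_\ft$.
\end{proposition}

\begin{proof}
We transform one field into the other in three steps, following the cycle along the way.

\emph{Step 1: the matching equation.} The restriction $\cU_{W_i}\to\Coul(\partial W_i)$ is surjective. Indeed, an element of $\Coul(\partial W_i)$ extends to a path in $\Coul(\partial W_i)$ supported in the collar, and this path lies in $\Coul(W_i)$. By Poincar\'e duality, its $\cH_{W_i}$-component can be removed by adding a coclosed form supported in the interior.

The system $W_{2*}W_{1*}c$ contains the equation which matches the boundary values on $Y_1$, with no compact term. We eliminate it by Lemma~\ref{lem elim}. Besides the variables belonging to $Y_0$, $Y_2$ and the base points, there remain triples
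\[ (y_1,u,y_2)\in\mathcal C(W_1)\times\Gamma_{Y_1}\times\mathcal C(W_2),\qquad u\cdot r_1y_1=r_0y_2, \]
modulo $\cG(W_1)\times\cG(W_2)$.

\emph{Step 2: change of gauge.} The orbits of $\cG(W_1)\times\cG(W_2)$ in $\Gamma_{Y_1}$ are open and are indexed by $\cT$. Our space is thus a disjoint union over $\cT$. On each part we fix $u$ and divide by its stabilizer, which consists of the pairs that agree on $Y_1$.

The quotient does not change if we drop both the Coulomb condition and the harmonicity of gauge transformations along $Y_1$. We then have the piecewise $L^2_{k+1}$ configurations on $(W,\ft)$ whose spinors and tangential components agree on $Y_1$. They are taken modulo continuous, piecewise $L^2_{k+2}$ gauge transformations. The conditions on $\partial W$ are as before.

Let $\cS_0$ be the space of piecewise $L^2_{k+1}$ configurations which are continuous across $Y_1$ and satisfy the double Coulomb condition on $W$. We claim that $\cS_0$ is a slice, with residual group $\Gamma_W$. Given a 1-form $a$, choose a piecewise $L^2_{k+2}$ function $\theta_1$ near $Y_1$ which vanishes on $Y_1$ and whose normal derivative has the same jump as the normal component of $a$. Then $a-d\theta_1$ is in $L^2_1(W)$. Project it to the double Coulomb slice by subtracting $d\theta_2$, with $\theta_2\in L^2_2(W)$. Since $\Delta\theta_2$ is piecewise $L^2_k$, tangential differentiation and the equation show that $\theta_2$ is piecewise $L^2_{k+2}$. An exact form in $\cS_0$ vanishes, which proves the claim. As in the note above, passing to this slice is an isomorphism of fields.

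\emph{Step 3: regularity across $Y_1$.} For $0\le j\le k$, let $\cS_j\subset\cS_0$ be the subspace on which the normal derivatives of order at most $j$ agree along $Y_1$. Let $\cF_j\subset\cF_{W_1}\oplus\cF_{W_2}$ be the subspace on which those of order less than $j$ agree. Then $\cS_k=\Coul(W)$ and $\cF_k=\cF_W$.

Let $y\in\cS_j$ with $j<k$. The terms of order zero in $\SW(y)$ lie in $\cF_{j+1}$. So $\SW(y)\in\cF_j$, and its image in $\cF_j/\cF_{j+1}$ is a linear function of $y$. Namely, it is the jump of $\partial_t^{j+1}$ of the spinor and of the tangential part of $a$. The corresponding jump of the normal part vanishes, because $d^*a=0$. Hence the kernel of this linear map is $\cS_{j+1}$.

The map is also surjective. By the trace theorem, a given jump is realized by a configuration near $Y_1$ with no normal component and with no jumps of lower order. Then $d^*a$ has no jumps of order at most $j$. Projecting to the slice subtracts $d\theta$ with $\Delta\theta=d^*a$, and $d\theta$ has no jumps of order at most $j+1$. Removing the $\cH_W$-component changes no jump either.

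Lemma~\ref{lem elim} now replaces $(\cS_j,\cF_j)$ by $(\cS_{j+1},\cF_{j+1})$. After $k$ such steps we reach the field of $(W,\ft)\xi$ and the system $(W,\ft)_*c$. Only finitely many $\ft$ have solutions, since the solution set of $W_{2*}W_{1*}c$ is compact.
\end{proof}

\subsection{The product cobordism}

\begin{proposition}\label{prop cyl}
Let $W=[0,T]\times Y$, with product data and no base points. There is an isomorphism $\h(Y;W\xi)\cong\h(Y;\xi)$, given by linear changes of variables and eliminations, under which $W_*$ is the identity.
\end{proposition}

\begin{proof}
Here $\Gamma_W=\Gamma_Y$, so we can regard the field of $W\xi$ as a field over $P$. An element of $\Coul(W)$ consists of a path $y=(b,\psi)$ in $\Coul(Y)$ and a form $\eta=\alpha+\gamma\,dt$. The form $\alpha(t)$ is exact and vanishes at both ends, and $\gamma(t)$ has mean zero on each component. The equation $\SW=0$ reads
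\begin{gather*}
\dot b+*db+q(\psi)-d\zeta(\psi)=0,\qquad \dot\psi+\slashed D_{B_0+b}\psi+\eta\cdot\psi=0,\\
\dot\alpha-d\gamma+d\zeta(\psi)=0,
\end{gather*}
where $\eta\cdot\psi=\rho(\alpha)\psi+\gamma\psi$.

In the second equation, replace $\eta$ by $(1-s)\eta+s\zeta(\psi)dt$ for $s\in[0,1]$. This changes only compact terms. The third equation says that $\eta-\zeta(\psi)dt=d\theta$ on $W$, where $\theta(t)$ is the primitive of $\alpha(t)$ with mean zero. The function $\theta$ vanishes at both ends. The substitution $\psi\mapsto e^{-s\theta}\psi$ is therefore a homeomorphism from the solutions for $s$ to the solutions for $s=0$, and it preserves boundary values. So we have a homotopy of cycles.

For $s=1$, the first two equations are $\dot y+F(y)=0$ and do not involve $\eta$. The map $\eta\mapsto\dot\alpha-d\gamma$ is an isomorphism onto the $L^2_k$ paths of exact forms. Indeed, on each eigenspace of the Laplacian it is, together with the gauge condition, a Dirichlet problem for $\alpha$. We scale the term $d\zeta(\psi)$ in the third equation to zero and eliminate $\eta$.

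Finally, rescale time and write $y=S_T(v+z,g)$, using Lemma~\ref{lem S}. The outgoing equation $y(1)-z=0$ becomes $v-y(0)=0$. A row operation and a linear homotopy replace $y(0)$ by $v$ in the first equation of \eqref{eq cob}. We have arrived at the transport $c^T$. The transports $c^t$, $0\leq t\leq T$, form a homotopy over $Z_\infty$, so $c^T$ represents the class of $c$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Finite dimensional approximation and the main results}\label{sec main}

\subsection{The case $b_1(Y)=0$}
Suppose that $b_1(Y)=0$ and that $B_0^t$ is flat. Then $\Gamma_Y$ is a compact torus. We use Sobolev norms defined by $D$. Let $V_n\subset\Coul(Y)$ be the sum of the eigenspaces of $D$ with eigenvalues in $[-n,n]$, let $V_n^-$ be its nonpositive part, and let $\pi_n$ be the projection to $V_n$.

On a bounded trajectory defined on $\R$ we have $|\CSD|<C_0$. By Lemma~\ref{lem traj}, all such trajectories lie in an open ball of some radius $R$. For large $n$, the closed ball of radius $2R$ in $V_n$ is an isolating neighborhood for the flow of $-\pi_nF$. Let $I_n$ be its Conley index. Manolescu's spectrum $\SWF(Y)$ is $\Sigma^{-V_n^-}I_n$, desuspended by a multiple of $\C$ which depends on the metric \cite{Man1}.

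\begin{proposition}\label{prop compare}
Let $\xi$ be a twist with $P$ compact and $\tilde P$ trivialized. For large $n$, there is an isomorphism of cohomology theories
\[ \h(Y;\xi)\cong\{\Th(\Ind(l,\Pi^-r)),\ \Sigma^{-V_n^-}I_n\}. \]
For $\xi=\xi_X$, and for $R$ and $n$ large, it takes $\BF(X)$ to the map constructed in \cite{Man1,Kha}.
\end{proposition}

\begin{proof}
For $s\in[0,1]$, put
\[ Q_s=(1-s)Q+s\pi_nQ\pi_n,\qquad O=\{v:\|\pi_nv\|<2R,\ \|(1-\pi_n)v\|<2R\}. \]
Consider solutions of $\dot y+Dy+Q_{s(t)}(y)=0$, where $s(t)$ is a step function with at most one jump. Lemma~\ref{lem conv} applies to bounded sequences of these. If $n\to\infty$, the limits are trajectories of $F$. Arguing by contradiction, we find $T_0$ such that the following holds for all large $n$:
\begin{equation}\label{eq isol}
\text{if $y([t-T_0,t+T_0])\subset\overline O$, then $\|y(t)\|<R$.}
\end{equation}

Fix such an $n$. Let $Z_s$ and $\overline Z_s$ be the sets of initial values of half-trajectories of $D+Q_s$ which stay in $O$ and in $\overline O$ respectively. Let $\cZ$ and $\overline\cZ$ be the families that they form over $[0,1]$. By Lemma~\ref{lem conv}, $\overline\cZ$ is closed and $\bigcup_s\overline Z_s$ has stable type.

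On bounded sets, $Q_s$ is Lipschitz for the $L^2$ norm. By unique continuation \cite[Lemma~7.1.3]{KM}, a half-trajectory is determined by its initial value. By Lemma~\ref{lem conv}, it depends continuously on this value and on $s$ over compact time intervals. Together with \eqref{eq isol}, this shows that $\cZ$ is open in $\overline\cZ$. Lemma~\ref{lem transport} applies equally to $Q_s$, and staying in $O$ is an open condition on $S_T(v+z,g)$.

\emph{Step 1: $\h(Z_0;\xi)\to\h(Z_\infty;\xi)$ is an isomorphism.} The half-trajectories which start in a bounded subset of $Z_\infty$ are uniformly bounded, by Lemma~\ref{lem traj}. By Lemma~\ref{lem conv}, they lie in the ball of radius $R$ after a uniform time. It follows that $Z_0$ is open in $Z_\infty$.

It also follows that, for any cycle or homotopy $c$ over $Z_\infty$, all solutions of $c^T$ have $z\in Z_0$ when $T$ is large. If the solutions of $c$ already lie over $Z_0$, this holds for every $T\ge0$. The first fact gives surjectivity, and the two together give injectivity.

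\emph{Step 2: $\h(\cZ;\xi)\to\h(Z_{s_0};\xi)$ is an isomorphism for each $s_0$.} Let $J$ be $\{s_0\}$ or $[0,1]$, and let $(c_s)_{s\in J}$ be an extended cycle for the family $(Z_s)_{s\in J}$. Choose a closed bounded neighborhood $N$ of its solution set on which $\kappa$ has precompact image. We take $N$ so small that it contains no other solutions over $\overline\cZ$. Restrict $c_s$ to the interior of $N$, transport it for time $T$ by $D+Q_s$ along paths in $O$, and require $z\in Z_{s'}$.

We claim that for large $T$ this is a cycle for the family over $(s,s')\in J\times[0,1]$. With the closed sets $N$, $\overline O$ and $\overline Z_{s'}$ in place of the open ones, the solution set is compact, by Lemmas~\ref{lem conv} and~\ref{lem transport}. So it suffices to show that no solution touches $\partial N$ or $\partial O$. A solution gives a half-trajectory with $s(t)$ jumping from $s$ to $s'$ at time $T$. By \eqref{eq isol}, it can touch $\partial O$ only before time $T_0$. Suppose that there were touching solutions with $T\to\infty$. A subsequence would converge, uniformly on $[0,T_0]$, to a solution of some $c_s$ in $N$ with a half-trajectory of $D+Q_s$ in $\overline O$, still touching $\partial N$ or $\partial O$. This contradicts the choice of $N$.

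The claim holds for homotopies as well. Taking $J=\{s_0\}$, we obtain a map $\Psi:\h(Z_{s_0};\xi)\to\h(\cZ;\xi)$. Where $s'=s$, we may decrease $T$ to $0$ and recover $c_s$. Hence $\Psi$ is a right inverse to restriction. Now take $J=[0,1]$. The restrictions of our cycle to the diagonal and to $\{s_0\}\times[0,1]$ are homotopic. The first represents $c$ and the second represents $\Psi(c_{s_0})$. Hence $\Psi$ is also a left inverse.

\emph{Step 3: the group $\h(Z_1;\xi)$.} For $s=1$, the equation is linear on the complement of $V_n$. So $Z_1=Z'\times B$, where $Z'\subset V_n$ consists of the points whose forward orbit stays in the open ball of radius $2R$, and $B$ is an open ball in the span $H_n$ of the eigenvectors with eigenvalue greater than $n$.

Enlarging $B$ to $H_n$ does not change the group. Indeed, by \eqref{eq M}, the field is isomorphic to the sum of a field on $\cE\times Z'$ and the inclusion of $B$ in $H_n$. In Proposition~\ref{prop finite}, the enlargement then replaces a finite dimensional open ball by a vector space.

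We may take $l$ and $r$ linear. Let $\Pi_n^-$ be the projection to the eigenvalues at most $n$. Choose a trivial subbundle $V_n'\subset\cF$ of finite rank such that $(l,\Pi_n^-r)$ is transverse to $V_n'\oplus V_n$, and let $U_n$ be the preimage of $V_n'\oplus V_n$. By Lemma~\ref{lem elim}, we eliminate the variable in $H_n$, and then the equations complementary to $V_n'\oplus V_n$. Using Proposition~\ref{prop dual} of the appendix, we obtain
\[ \h(Z_1;\xi)\cong\{(U_n\times Z')^+,S^{V_n'\oplus V_n}\}\cong\{\Th(U_n),S^{V_n'}\wedge I_n\}. \]
Since $\Ind(l,\Pi^-r)=[U_n]-[V_n']-[V_n^-]$, this proves the first statement.

\emph{Step 4: the class $\BF(X)$.} The solutions of \eqref{eq BF} form a compact set. Choose $R_X$ so that they satisfy $\|y\|<R_X$. Take $R$ so large that their half-trajectories, and the image under $r_1$ of the closed ball of radius $R_X$, lie in the open ball of radius $R$. Let the projections $\hat\pi_n$ to $V_n'$ converge strongly to the identity, and write $\SW=\hat D_w+\hat Q$. Consider the system
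\[ \hat D_wy+(1-s)\hat Q(y)+s\hat\pi_n\hat Q(y)=0,\qquad r_1y=z\in Z_s,\qquad\|y\|<R_X. \]

For large $n$ this is a cycle for $\cZ$. Otherwise, there are solutions over $\overline\cZ$ with $n\to\infty$ such that $\|y\|=R_X$, or such that the half-trajectory touches $\partial O$ before time $T_0$. Along this sequence $\hat D_wy$ is precompact, and so is $\Pi^-r_1y$ by Lemma~\ref{lem conv}. A subsequence therefore converges to a solution of \eqref{eq BF}, and the half-trajectories converge uniformly on $[0,T_0]$. This contradicts the choice of $R_X$ and $R$.

For $s=0$ we have $\BF(X)$. For $s=1$, the eliminations of Step~3 leave the map
\[ (y,z')\mapsto(\hat\pi_n\SW(y),\ \Pi_n^-r_1y-z'),\qquad y\in U_n,\quad\|y\|<R_X,\quad z'\in Z'. \]
Under Proposition~\ref{prop dual}, it corresponds to the map $\Th(U_n)\to S^{V_n'}\wedge I_n$ induced by $(\hat\pi_n\SW,\Pi_n^-r_1)$. This is the map of \cite{Man1} and \cite[\S4]{Kha}.
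\end{proof}

\subsection{The main results}

\begin{proof}[Proof of Theorem~\ref{thm glue}]
This is the content of Propositions~\ref{prop cob}, \ref{prop glue} and~\ref{prop cyl}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm main}]
Proposition~\ref{prop cob} gives independence of the choices in the interior of $X$. Given two choices of metric and connection on $Y$, let $W$ be a cylinder which interpolates between them, and let $W'$ be a cylinder in the other direction. For these compositions $\cT$ has one element. By Theorem~\ref{thm glue} and Proposition~\ref{prop cob}, both $W'_*W_*$ and $W_*W'_*$ are isomorphisms for every twist. Hence $W_*$ is an isomorphism. It does not depend on the interpolation, and these isomorphisms are compatible with composition. By Theorem~\ref{thm glue}, $W_*$ takes $\BF(X)$ to $\BF(X\cup W)$. This proves the invariance.

Suppose that $b_1(Y)=0$. The bundle $\tilde P$ of $\xi_X$ is associated to a homomorphism from the lattice $H^1(X;\Z)$ to the torus $\Gamma_Y$. This homomorphism extends to $\cH_X$, so the bundle is trivial. By \cite[Proposition~2]{Kha}, the index of $(\hat D_w,\Pi^-r_1)$ on $\cU_X$ is the Dirac index bundle minus $\R^{b^+(X)}$. Apply Proposition~\ref{prop compare}, and desuspend both sides by the multiple of $\C$ which normalizes $\SWF(Y)$. We obtain \eqref{eq old}.

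If $Y$ is empty, \eqref{eq BF} is the monopole map over $\Pic(X)$. Its image under Proposition~\ref{prop finite} and Lemma~\ref{lem elim} is the finite dimensional approximation of \cite{BF}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor pair}]
The stable set of $Y\sqcup-Y$ is the product of the two stable sets. Hence the product of cycles gives a bilinear map
\[ \h(Y;\xi_{X_0})\times\h(-Y;\xi_{X_1})\to\h(Y\sqcup-Y;\xi_{X_0\sqcup X_1}). \]
It takes $(\BF(X_0),\BF(X_1))$ to $(X_0\sqcup X_1)_*(1)$. Apply the map induced by $[0,T]\times Y$, regarded as a cobordism from $Y\sqcup-Y$ to $\emptyset$. By Theorem~\ref{thm glue}, the $\ft$-component of the result is the invariant of $(X,\ft)$ with two base points $o_0,o_1$.

This invariant is the pull-back of $\BF(X,\ft)$ to the circle bundle $(S^1\times S^1\times\cH_X)/\Gamma_X$ over $\Pic(X)$. A path $\gamma$ from $o_0$ to $o_1$ defines the section $w\mapsto(1,\exp(-\int_\gamma w),w)$ of this bundle. Restriction to the section gives $\BF(X,\ft)$. The pairing is the composite of these operations.
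\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Conley indices and stable sets}\label{app}

We refer to \cite{Sal} for Conley index theory. Let $A$ be an isolating neighborhood for an equivariant flow on a finite dimensional representation $V$, with maximal invariant set $S$. Let $A^+$ and $A^-$ be the sets of points whose forward, respectively backward, orbit stays in $A$. Let $Z'\subset A^+$ be the set of points whose forward orbit stays in the interior of $A$. Since $A$ is isolating, $Z'$ is open in $A^+$.

Call a compact pair $(K_1,K_2)$ in $A$ \emph{adapted} if $K_1\cap A^+\subset Z'$ and $K_2\cap A^+=\emptyset$. These are the hypotheses under which \cite{Man1,Kha} obtain a map to the Conley index.

Every adapted pair lies in an adapted index pair, by the following variant of the construction in \cite[Appendix]{Man1}. Write $\mathcal P(K)$ for the set of points reached from $K$ by flowing forward inside $A$. For compact $K$, it is compact if $K\supset A^-$ or if $K\cap A^+=\emptyset$. Let $K_0$ be a small compact neighborhood of $S$, and put
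\[ N_0=\mathcal P(K_0\cup K_1\cup A^-),\qquad L=\mathcal P(K_2\cup(N_0\cap\partial A)),\qquad N=N_0\cup L. \]
Then $N_0\cap A^+\subset Z'$, so $N_0\cap\partial A$ misses $A^+$. Both $N$ and $L$ are positively invariant in $A$, and $N\cap\partial A\subset L$. Hence $(N,L)$ is an adapted index pair.

\begin{proposition}\label{prop dual}
Let $(N,L)$ be an adapted index pair and $K$ a finite pointed $G$-complex. Sending a map $f$ to the map $(x,z)\mapsto f(x)-z$, defined where $f(x)$ is not the base point, gives an isomorphism
\[ \{K,N/L\}\cong\{K\wedge Z'^+,S^V\}. \]
The same holds after smashing both targets with a representation sphere.
\end{proposition}

\begin{proof}
The zero set is a copy of $f^{-1}(N\cap A^+)$, which is compact, so the map is defined. Equivariant Alexander duality \cite[Theorem~III.4.1]{LMS} says that, for a compact $G$-ENR pair $(X,X')$ in $V$, the difference map is a $V$-duality between $X/X'$ and the mapping cone of $V\setminus X\to V\setminus X'$. Apply this to decreasing neighborhoods of the compact pair $(A^+,A^+\setminus Z')$ and pass to the colimit. After excision, we find that the difference map gives an isomorphism
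\[ \{K,\mathcal C\}\cong\{K\wedge Z'^+,S^V\}, \]
where $\mathcal C$ is the mapping cone of the inclusion $A\setminus A^+\to(A\setminus A^+)\cup Z'$.

The compact subpairs of this pair are exactly the adapted pairs. So the left side is the colimit of the corresponding groups for the mapping cones of adapted index pairs. By \cite[\S5]{Sal}, we can enlarge $L$ to a sublevel set of a Lyapunov function, still disjoint from $A^+$, so that $L\to N$ is a cofibration. For such pairs the mapping cone is equivalent to $N/L$. Finally, an inclusion of index pairs is homotopic to a flow map, and hence induces a homotopy equivalence of the quotients (see \cite[Appendix~A]{Kha}). The colimit is therefore $\{K,N/L\}$.
\end{proof}

\end{document}
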